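# Two-variable linear systems and deterministic MDPs in Õ(mn) time and linear space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a strongly polynomial Las Vegas algorithm that solves $m$ linear inequalities in $n$ variables, with two variables per inequality, in $\tilde O(mn)$ time and $O(m+n)$ space. It also solves deterministic Markov decision processes with arbitrary discount factors. This removes the time–space trade-off of Karczmarz (SODA 2022). We also improve the deterministic $O(mn^2\log m)$ bound of Hochbaum and Naor by a polynomial factor, and we solve discounted all-pairs shortest paths in $\tilde O(mn)$ time.

## 1. Introduction

A *2VPI system* is a system of $m$ linear inequalities in $n$ real variables, each involving at most two variables. A *monotone* system is given by a directed multigraph $G=(V,E)$ and has the form
$$x_v\le f_e(x_w):=c_e+\gamma_e x_w\qquad\text{for all } e=(v,w)\in E,\quad \gamma_e>0. \tag{1}$$
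If (1) is feasible, its *pointwise maximal solution* $x^*\in(\mathbb R\cup\{\infty\})^V$ is the coordinatewise supremum of the feasible points.

If every $\gamma_e<1$ and every vertex has an outgoing edge, then (1) describes a deterministic Markov decision process (DMDP). In that case $x^*$ is the vector of optimal costs. Choosing at each vertex an edge that holds with equality at $x^*$ gives an optimal policy [MTZ10].

We count arithmetic operations and comparisons, and we measure space in stored numbers. The notation $\tilde O$ hides factors polylogarithmic in $m$ and $n$.

### Previous results

| Source | Time | Space | Type |
|---|---|---|---|
| Megiddo [M83a] | $O(mn^3\log m)$ | $O(m+n)$ | deterministic |
| Hochbaum–Naor [HN94] | $O(mn^2\log m)$ | $O(m+n^2)$ | deterministic |
| Cohen–Megiddo [CM94] | $\tilde O(mn+n^3)$ | $O(m+n^2)$ | randomized |
| Karczmarz [K22], any $h\in[1,n]$ | $\tilde O(mnh+(n/h)^3)$ | $O(m)+\tilde O(n^2/h)$ | randomized |

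The best time in [K22] is $\tilde O(mn+m^{3/4}n^{3/2})$. With linear space, it is $\tilde O(mn+n^3)$. To my knowledge, [K22] and [HN94] remain the best randomized and deterministic strongly polynomial bounds.

Two special cases have faster algorithms. DMDPs with one common discount factor take $O(mn)$ deterministic time [MTZ10]. The case $\gamma\equiv1$ is real-weighted shortest paths, recently solved in almost-linear time [HLLZ26]. Recent work on 2VPI optimization [DKNOV24] and on general discounted MDPs [GST26] treats broader problems and does not improve the table.

### New results

**Theorem 1.** There is a strongly polynomial Las Vegas algorithm that, given a 2VPI system, finds a feasible point or correctly reports infeasibility. It takes $O(mn\log^6 m)$ expected time and $O(m+n)$ space. For a feasible monotone system it also returns $x^*$. In particular, it solves DMDPs with arbitrary discount factors.

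Restarting long runs gives $\tilde O(mn)$ time with high probability. Up to logarithmic factors in time, Theorem 1 dominates every point of the trade-off in [K22]. It is polynomially faster than all of them when $m\le n^{2-\varepsilon}$. For $m=O(n)$, the time drops from $\tilde O(n^{9/4})$, or $\tilde O(n^3)$ in linear space, to $\tilde O(n^2)$. Like the trade-off algorithm of [K22], it does not output an explicit certificate of infeasibility.

**Theorem 2.** The same problems have a deterministic strongly polynomial algorithm with running time $(mn+m^{3/4}n^{3/2})\,n^{o(1)}\log m$.

This beats [HN94] by a factor of at least $n^{3/4-o(1)}$ at every density.

In *discounted all-pairs shortest paths*, all $\gamma_e$ lie in $(0,1)$. For all $s,t$, we want the infimum $\delta(s,t)$ of $\sum_i c_{e_i}\prod_{j<i}\gamma_{e_j}$ over walks $e_1\dots e_k$ from $s$ to $t$. The previous bounds were $\tilde O(m^{3/4}n^{3/2})$ for a common discount factor and $O(mn^2)$ in general; see [K22].

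**Theorem 3.** Discounted all-pairs shortest paths can be solved in $O(mn+n^2\log n)$ deterministic time for a common discount factor, and in $\tilde O(mn)$ Las Vegas time for arbitrary discount factors.

The first bound answers a question of [MTZ10], and the second answers a question of [K22].

### Approach and credit

Following [CM94], we apply parametric search [M83b] to repeated squaring of a matrix of piecewise linear functions. We restrict the matrices to random hub sets, as in [UY91, Z02, K22]. The cubic terms in earlier bounds are the cost of multiplying such matrices.

The main new idea is to avoid forming the products. Bellman–Ford passes in $G$ reveal which entries still have a relevant breakpoint. We compute just one random such entry per column and use it to guide the search. Random pivots in parametric search are an established idea; see, for example, [Ch99].

We also give a new procedure that compares $n$ given numbers with the coordinates of $x^*$. It uses parent graphs as in [AS80, RW09], and it lets one refuted query refute others as in [CM94]. Its sampling analysis resembles that of least-element lists [Co97]. Its time bound also holds on infeasible systems, which we need to obtain zero error.

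## 2. Preliminaries

By deleting unused variables and adding trivial variables and constraints, we may assume $m\ge n\ge 8$.

**Reduction to monotone systems.** We use the standard reduction [HMNT93]. Every nontrivial inequality can be written as $\alpha\lambda-\beta\mu\le c$, where $\alpha,\beta>0$ and $\lambda,\mu$ are literals $\pm x_v$. Introduce a variable $y_\lambda$ for each literal, and impose
$$\alpha y_\lambda-\beta y_\mu\le c,\qquad \beta y_{-\mu}-\alpha y_{-\lambda}\le c.$$
A solution $x$ gives the solution $y_\lambda=\lambda$. A solution $y$ gives the solution $x_v=(y_{x_v}-y_{-x_v})/2$. From now on we consider only (1).

**Walks.** For a walk $P=e_1\dots e_k$ from $s$ to $t$, put $f_P=f_{e_1}\circ\dots\circ f_{e_k}$, with $f_P(\pm\infty)=\pm\infty$. The empty walk gives the identity. The slope of $f_P$ is the *gain* of $P$. Every feasible $x$ satisfies $x_s\le f_P(x_t)$, and so does $x^*$.

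For a cycle $C$ through $s$, let $C_s$ denote $C$ read as a closed walk from $s$. If a closed walk $Q$ at $s$ has gain less than 1, the fixed point $\phi(Q)$ of $f_Q$ is an upper bound on $x_s$.

**Low and high values.** In a feasible system, a value $z$ is *low at $v$* if $z\le x_v^*$, and *high at $v$* otherwise. We use two facts.

* **(F1)** Let $P$ be a walk from $s$ to $t$. If $z$ is high at $t$, then $f_P(z)$ is high at $s$. Equivalently, if $z$ is low at $s$, then $f_P^{-1}(z)$ is low at $t$.
* **(F2)** If $a\in[-\infty,\infty)^V$ is low in every coordinate, then some feasible $x$ satisfies $x\ge a$. Indeed, the feasible set is a polyhedron closed under coordinatewise maximum.

**Propagation.** Define
$$(\Phi y)_w=\max\Big(y_w,\max_{e=(v,w)}f_e^{-1}(y_v)\Big),\qquad (\Psi y)_v=\min\Big(y_v,\min_{e=(v,w)}f_e(y_w)\Big).$$
Each application takes $O(m)$ time. We have $(\Phi^ky)_t=\max_{s,P} f_P^{-1}(y_s)$ and $(\Psi^ky)_s=\min_{t,P} f_P(y_t)$, where $P$ ranges over walks from $s$ to $t$ with at most $k$ edges.

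**Shostak's theorem.** Substituting $x\mapsto -x$ gives the *mirror* system, which is monotone on the reversed graph. A *lasso* at $v$ consists of a simple path $P$ from $v$ to some $w$ and a simple cycle $C$ through $w$ of gain less than 1. Its value is $f_P(\phi(C_w))$.

Let $U_v$ be the least value of a lasso at $v$, or $\infty$ if there is none. Define $U'$ in the same way for the mirror. Call a simple cycle *contradictory* if it has gain 1 and negative constant term.

**Fact** ([S81]; see also [AS80, K22]). System (1) is feasible if and only if it has no contradictory cycle and $-U'\le U$. If it is feasible, then $x^*=U$.

Call a vector $u\in(\mathbb R\cup\{\infty\})^V$ *valid* if every feasible $x$ satisfies $x\le u$.

**Lemma 4 (verification).** Given valid vectors $u$ for (1) and $u'$ for its mirror, there is a test, using $O(mn)$ time and linear space, with these properties.

1. If it accepts, it produces a feasible point, and $u=x^*$.
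2. It accepts whenever (1) is feasible, $u=U$ and $u'=U'$.

*Proof.* Let $A=\{v:u_v<\infty\}$ and $B=V\setminus A$. Let $B_1=\{v\in B:u'_v<\infty\}$ and $B_0=B\setminus B_1$.

On $A$, put $y=u$ and $d=0$. On $B$, start from $y^0=-u'$ on $B_1$ and $y^0=0$ on $B_0$, and compute $y=\Psi^ny^0$ within $G[B]$. For $v\in B$, let $d_v>0$ be the least gain of a walk in $G[B]$ that starts at $v$ and has at most $n$ edges.

Accept if $d_v\le\gamma_ed_w$ for every edge $e=(v,w)$, and $y+Td$ is feasible for some $T\ge0$. The latter is a one-variable problem. Upon acceptance, $y+T'd$ is feasible for all $T'\ge T$. Hence $x^*\ge u$, and validity gives equality.

Now assume the hypotheses of (2). No edge goes from $B$ to $A$, or from $B_1$ to $B_0$. Since $G[B]$ has no cycle of gain less than 1, $d_v$ is the least gain over all walks from $v$. So $d$ passes its test.

The vector $-u'$ satisfies the edges inside $B_1$. Every cycle inside $B_0$ has gain 1 and nonnegative constant term. Thus any walk $P$ in $G[B]$ can be cut at its first vertex in $B_1$, if any, and stripped of cycles, without increasing $f_P(y^0_{\mathrm{end}(P)})$. So $y$ is the minimum over all walks, and it satisfies the edges inside $B$. The edges inside $A$ hold for $u$, and those from $A$ to $B$ hold for large $T$. ∎

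## 3. Locating many values at once

A *query* $(v,\xi)$, with $\xi\in\mathbb R$, asks whether $\xi$ is high or low at $v$.

**Proposition 5.** A set of queries, at most one per vertex, can be answered in $O(mn\log n)$ expected time and linear space. The answers are always correct if (1) is feasible. The time and space bounds hold for every system.

### 3.1 The trace of a query

Let $y^0$ equal $\xi$ at $v$ and $-\infty$ elsewhere. The *labels* after round $j$ are $y^j=\Phi y^{j-1}$. A vertex $w$ is *raised* in round $j\ge1$ if $y_w^j>y_w^{j-1}$. We regard $v$ as raised in round 0.

When $w$ is raised in round $j\ge 1$, its *parent edge* becomes the first edge $e=(w',w)$, in a fixed order, with $f_e(y_w^j)=y_{w'}^{j-1}$. The parent $w'$ was raised in round $j-1$, since otherwise $w$ would have received this label earlier. Let $H_j$ be the graph of parent edges after round $j$.

**Lemma 6.** Suppose (1) is feasible, and consider the labels $y^j$.

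(a) In $H_j$, the parent of a vertex with a high label has a high label. If any label is high, then $\xi$ is high.

(b) The labels on a cycle of $H_j$ are all high if its gain is less than 1, and all low otherwise.

(c) Suppose $H_j$ has no cycle of gain less than 1, and $w$ is raised to a high label in round $j$. Then following parents from $w$ traces a simple path with at least $j$ edges and only high labels. The path ends at $v$, which has no parent.

(d) If $\xi$ is high, then in every round some vertex is raised to a high label.

*Proof.* Let $\tau(w)\le j$ be the last round in which $w$ was raised. Every edge $e=(w',w)$ of $H_j$ satisfies
$$f_e(y_w^j)=y_{w'}^{\tau(w)-1}\le y_{w'}^j,\qquad \tau(w')\ge\tau(w)-1. \tag{2}$$
Part (a) follows from (2) and (F1).

For (b), the first inequality in (2) is strict on the cycle edge whose tail has the largest $\tau$. Composing around the cycle $C$ gives $f_{C_w}(y_w^j)<y_w^j$ for every $w\in C$. If the gain is less than 1, this says $y_w^j>\phi(C_w)\ge x_w^*$. Otherwise $f_{C_w}(z)-z$ is nondecreasing. It is nonnegative at $x_w$ for any feasible $x$, so $y_w^j<x_w$.

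For (c), parts (a) and (b) show that following parents never enters a cycle. It therefore ends at a parentless vertex with a finite label. This must be $v$, with $\tau(v)=0$. By (2), at least $j$ steps are needed.

For (d), round 0 is clear. Suppose the claim fails in round $j\ge1$. By (F2), choose a feasible $x$ that dominates all low labels, and put $z=\max(x,y^j)$. Consider an edge $e=(w',w)$.

* If $y_{w'}^j\le x_{w'}$, then $z_{w'}=x_{w'}\le f_e(z_w)$.
* Otherwise the label of $w'$ is high, so it did not change in round $j$. Then $z_{w'}=y_{w'}^{j-1}\le f_e(y_w^j)\le f_e(z_w)$.

So $z$ is feasible and $z_v\ge\xi>x_v^*$, a contradiction. ∎

### 3.2 Probing a query

A *probe* uses a *floor* $\alpha\in[-\infty,\infty)^V$, which must be low everywhere if (1) is feasible. It runs rounds $j=1,2,\dots$ of the trace and applies these rules after each round.

1. If $H_j$ has a cycle of gain less than 1, answer HIGH.
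2. Otherwise, if at most $j$ vertices $w$ have $y_w^j>\alpha_w$, answer LOW.

The probe stops within $n$ rounds. A round takes $O(m)$ time, since the cycles of $H_j$ are disjoint.

In a feasible system, HIGH is correct by Lemma 6(a,b). LOW is correct too. Indeed, if $\xi$ is high and rule 1 does not apply, Lemma 6(c,d) gives $j+1$ high labels, and these exceed the floor.

A probe answering HIGH in round $j$ also returns a *witness set* $Z_v$ with $|Z_v|\ge j$, and the values $\eta_{v,w}=y_w^{j-1}$ for $w\in Z_v$. To construct it, note that the detected cycle is new, so it contains a vertex raised in round $j$. The parent $w'$ of that vertex was raised in round $j-1$. Let $Z_v$ consist of $w'$ and its ancestors in $H_{j-1}$.

In a feasible system $y_{w'}^{j-1}$ is high by (F1). By Lemma 6(c), $|Z_v|\ge j$ and every $\eta_{v,w}$ is high.

In an infeasible system this set might have fewer than $j$ vertices. In that case let $Z_v$ be all vertices with finite $y^{j-1}$-label instead. There are at least $j$ of them, because either $j=1$ or rule 2 did not apply in round $j-1$.

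### 3.3 Proof of Proposition 5

Identify each query $(v,\xi_v)$ with its vertex, and let $Y^v$ be the vector $y^n$ of its trace. Put $K=\lceil\log_2n\rceil$ and start with $\alpha\equiv-\infty$. For $k=0,\dots,K$, run the following phase with $p_k=2^{k-K}$.

1. Sample each unanswered query independently with probability $p_k$. Answer the sampled queries by probing them with floor $\alpha$.
2. Replace $\alpha$ by the maximum of $\alpha$ and the vectors $Y^v$ of the sampled LOW queries. Since $\Phi$ commutes with maxima, this needs only one computation of $\Phi^n$.
3. Let $\beta_w$ be the least $\eta_{v,w}$ returned in this phase, or $\infty$ if there is none. Answer HIGH to every unanswered $v$ with $\xi_v\ge(\Psi^n\beta)_v$.

Since $p_K=1$, all queries are answered. Correctness follows from (F1). The space is linear because the probes run one at a time. Steps 2 and 3 cost $O(mn)$ per phase, so it remains to bound the probes. This part does not use feasibility.

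Let $r(v,\alpha)$ be the number of rounds in a probe of $v$. It is nonincreasing in $\alpha$, and rule 2 gives
$$r(v,\alpha)\le1+|\{w:Y_w^v>\alpha_w\}|. \tag{3}$$
Condition on the state at the start of phase $k$. This determines the answer, and any witness set, that each unanswered query would get if sampled. Let $\alpha'$ be the floor after the phase. In any fixed list of queries, the expected number preceding the first sampled one is at most $1/p_k$. (If none is sampled, we count the whole list.)

*Queries that would be LOW.* For each $w$, list them by decreasing $Y_w^v$. Only those preceding the first sampled one can have $Y_w^v>\alpha'_w$. By (3), the expected sum of $r(v,\alpha')$ over these queries is at most $n+n/p_k$.

*Queries that would be HIGH.* For each $w$, list those with $w\in Z_v$ by increasing $\eta_{v,w}$. Suppose $v$ does not precede the first sampled one. Then $\beta_w\le\eta_{v,w}=f_P^{-1}(\xi_v)$ for some walk $P$ from $v$ to $w$ with at most $n$ edges. Hence $(\Psi^n\beta)_v\le\xi_v$, and $v$ is answered in this phase. The expected sum of $|Z_v|$ over the queries left unanswered is therefore at most $n/p_k$. Moreover, $r(v,\alpha')\le r(v,\alpha)\le|Z_v|$.

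Thus the expected number of probe rounds in phase $k+1$ is at most $p_{k+1}(n+2n/p_k)\le5n$. In phase 0 it is at most $p_0n^2\le n$. ∎

## 4. Implicit repeated squaring

**Proposition 7.** There is a procedure, using $O(mn\log^6m)$ expected time and linear space, that either correctly reports infeasibility or returns a valid vector $u$. With probability at least $7/8$, one of the following holds:

* it reports infeasibility;
* $u\le U$ and there is no contradictory cycle.

### 4.1 Hubs and walk families

Let $\Lambda=\lceil\log_2n\rceil+1\ge4$. Give each vertex an independent uniform number $\rho_v\in\{1,\dots,2^\Lambda\}$. For $0\le i\le\Lambda$, put
$$S_i=\{v:\rho_v\le4\Lambda^22^{\Lambda-i}\}.$$
Then $V=S_0\supseteq S_1\supseteq\cdots$, and each vertex lies in $S_i$ with probability $\min(1,4\Lambda^2/2^i)$.

A *level-$i$ schedule* is a sequence of $2^i$ steps, each of which traverses an edge or stays in place. For $0<r<2^i$, the position after step $r$ must lie in $S_{\nu(r)}$, where $2^{\nu(r)}$ is the largest power of 2 dividing $r$.

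For $s,t\in S_i$, let $\mathcal W_i(s,t)$ be the set of walks from $s$ to $t$ that have a level-$i$ schedule. Define
$$F_{st}^i=\min_{P\in\mathcal W_i(s,t)}f_P.$$
We ignore pairs with no such walk. Each $F_{st}^i$ is a concave, increasing, piecewise linear bijection of $\mathbb R$. The family $\mathcal W_i(s,s)$ contains the empty walk. Splitting a schedule at its midpoint gives
$$\mathcal W_i(s,t)=\bigcup_{w\in S_{i-1}}\mathcal W_{i-1}(s,w)\,\mathcal W_{i-1}(w,t),\qquad F_{st}^i=\min_{w\in S_{i-1}}F_{sw}^{i-1}\circ F_{wt}^{i-1}. \tag{4}$$

**Lemma 8.** Fix a simple cycle $C$. With probability at least $1-1/(16n^2)$, there are $i\le\Lambda$ and $s\in C\cap S_i$ with $C_s\in\mathcal W_i(s,s)$.

*Proof.* Put $g_j=\lceil2^j/\Lambda\rceil$, $\ell_0=1$ and $\ell_{j+1}=2\ell_j-g_j+1$. By induction, $\ell_j\ge2^j(1-j/(2\Lambda))\ge2^{j-1}$ for $j\le\Lambda$. In particular $\ell_j\ge g_j$.

Let $i\le\Lambda$ be least with $2^{i-1}\ge|C|$. Then $g_j\le\lceil2^{i-2}\rceil\le|C|$ for all $j\le i$.

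The set $S_j$ misses a given set of $g_j$ vertices with probability at most $e^{-4\Lambda}\le1/(16n^4)$. Take a union bound over at most $n(\Lambda+1)\le n^2$ events. With the stated probability, for every $j\le i$, every $g_j$ consecutive vertices of $C$ include a vertex of $S_j$.

Assume this holds. We show by induction on $j\le i$ that every walk $P$ along $C$, with ends in $S_j$ and at most $\ell_j$ edges, belongs to $\mathcal W_j$. This is clear for $j=0$.

Consider such a $P$ for $j+1$. If $|P|\le\ell_j$, append the empty walk and use (4). Otherwise, split $P$ at a vertex of $S_j$ whose distance from the start lies in $[\ell_j-g_j+1,\ell_j]$. Both parts have at most $\ell_j$ edges, so (4) applies again.

Finally, $C$ contains some $s\in S_i$, and $|C|\le\ell_i$. ∎

### 4.2 Windows and live pairs

We maintain vectors $a\in[-\infty,\infty)^V$ and $b\in(-\infty,\infty]^V$. Over time $a$ only increases and $b$ only decreases. At level $i$, the *window* of $(s,t)\in S_i^2$ is the open interval
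$$J_{st}=\{z\in\mathbb R: z>a_t,\ F_{st}^i(z)<b_s\}.$$
The pair is *live* if its window contains a breakpoint of $F_{st}^i$.

Let $L_{st}$ be the linear piece of $F_{st}^i$ immediately to the right of $a_t$. Let $R_{st}$ be the piece immediately to the left of $(F_{st}^i)^{-1}(b_s)$. At infinite endpoints these mean the first and last piece. We regard pieces as affine functions on all of $\mathbb R$.

The left end of a window is set by the target, and the right end by the source. This lets us compute a whole column of $L$, or a whole row of $R$, at once.

**Lemma 9.** Each of the following takes $O(2^im)$ time and linear space:

* for one $t$, computing $L_{st}$ for all $s$;
* for one $s$, computing $R_{st}$ for all $t$.

*Proof.* Order lines by their values immediately to the right of $a_t$. If $a_t=-\infty$, use their values at all sufficiently negative arguments. A comparison takes constant time, and composing on the left with $f_e$ preserves the order.

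Run dynamic programming backward through the $2^i$ steps, starting with the identity at $t$. Keep the least line at each vertex, and discard lines at vertices that the schedule forbids at that step. This gives every $L_{st}$.

For $R_{st}$, note that $(F_{st}^i)^{-1}=\max_Pf_P^{-1}$ and $f_{Pe}^{-1}=f_e^{-1}\circ f_P^{-1}$. Run forward from $s$, keeping at each vertex the inverse line that is greatest immediately to the left of $b_s$. ∎

**Lemma 10.** In $O(|S_i|2^im\log n+n)$ time and linear space, we can find all targets $t$ that have a live pair $(s,t)$, and choose a uniformly random such $s$ for each. The choices for different targets need not be independent.

*Proof.* The window is nonempty exactly when $L_{st}(a_t)<b_s$. It is also nonempty exactly when $a_t<R_{st}^{-1}(b_s)$.

Let $\sigma^L_{st}$ and $\sigma^R_{st}$ be the slopes of $L_{st}$ and $R_{st}$ if the window is nonempty, and 0 otherwise. Each can be computed from its own line without knowing the other. By concavity, $\sigma^L_{st}\ge\sigma^R_{st}$, with strict inequality exactly for live pairs.

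Order $S_i$ uniformly at random as $s_1,s_2,\dots$. Given an index $r_t$ for every $t$, we can compute all the numbers
$$\Delta_t=\sum_{j\le r_t}\sigma^L_{s_jt}-\sum_{j\le r_t}\sigma^R_{s_jt}$$
by applying Lemma 9 once per target and once per source. Only one accumulator per target is stored.

We have $\Delta_t>0$ exactly when some $(s_j,t)$ with $j\le r_t$ is live. A simultaneous binary search with $O(\log n)$ such passes therefore finds the first live source of every target. ∎

Level $i-1$ will end when it has no live pair. We save the vectors $\bar a,\bar b$ from that moment and begin level $i$ with
$$a=\Phi^{2^i}\bar a,\qquad b=\Psi^{2^i}\bar b. \tag{5}$$
Throughout level $i$ we then have $a\ge\bar a$ and $b\le\bar b$. For $s,w,t\in S_{i-1}$ we also have
$$F_{wt}^{i-1}(a_t)\ge\bar a_w,\qquad b_s\le F_{sw}^{i-1}(\bar b_w). \tag{6}$$

**Lemma 11.** During level $i$, the function $F_{st}^i$ has at most $m$ breakpoints in $J_{st}$. For one given pair, they can be listed in $O(2^im+m\log m)$ time and linear space.

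*Proof.* At level 0, compute the lower envelope of the edges from $s$ to $t$, including the identity if $s=t$.

For $i\ge1$, use bars for the windows and lines at the end of level $i-1$. Define
$$G_{st}=\min_{w\in S_{i-1}}\bar R_{sw}\circ\bar L_{wt}.$$
Two applications of Lemma 9 produce these at most $n$ lines. Each comes from a walk in $\mathcal W_i(s,t)$, so $G_{st}\ge F_{st}^i$.

We claim that equality holds on $J_{st}$. Take $z\in J_{st}$, let $w$ attain the minimum in (4), and put $y=F_{wt}^{i-1}(z)$. By (6),
$$y>\bar a_w,\qquad F_{sw}^{i-1}(y)<b_s\le F_{sw}^{i-1}(\bar b_w).$$
Thus $y<\bar b_w$. Together with $z>\bar a_t$, this gives $z\in\bar J_{wt}$. Since $b_s\le\bar b_s$, we also have $y\in\bar J_{sw}$.

Neither of these old windows contains a breakpoint. Hence $y=\bar L_{wt}(z)$ and $F_{sw}^{i-1}(y)=\bar R_{sw}(y)$, which proves the claim.

It follows that $J_{st}=\{z>a_t:G_{st}(z)<b_s\}$. We read the required breakpoints from the lower envelope $G_{st}$. ∎

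### 4.3 The procedure

Start with $a\equiv-\infty$ and $b\equiv u\equiv\infty$. For $i=0,\dots,\Lambda$, do the following.

1. If $i>0$, apply (5).
2. While some pair is live, perform this *iteration*.
   * For every $t$ that has a live pair, choose a random live $(s,t)$ by Lemma 10. List its $k$ breakpoints in $J_{st}$ by Lemma 11, and let $\xi_t$ be the $\lceil k/2\rceil$-th smallest.
   * Answer all queries $(t,\xi_t)$ by Proposition 5.
   * For each LOW answer, set $a_t=\xi_t$.
   * Let $\beta_t=\xi_t$ for HIGH answers and $\beta_t=\infty$ elsewhere. Set $b=\min(b,\Psi^{2^i}\beta)$.
3. For each $s\in S_i$, compute $D=L_{ss}$.
   * If no real $z\in[a_s,b_s)$ satisfies $z\le D(z)$, report infeasibility and stop.
   * Otherwise set $u_s=\min(u_s,b_s)$. If $D$ has slope less than 1, also replace $u_s$ by the minimum of $u_s$ and the fixed point of $D$.

Finally, return $\Psi^{2n}u$.

**Lemma 12.** For every system and every choice of hubs, a level has $O(\log^2m)$ iterations in expectation.

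*Proof.* Give a pair with $k$ breakpoints in its window the weight $\lceil\log_2(k+1)\rceil$. This is at most $B:=\lceil\log_2(m+1)\rceil$. Windows only shrink, so weights never increase.

Fix a target $t$ with $N$ live sources, and sort them by their median breakpoints. The chosen source has a uniformly random rank $r$.

A LOW answer removes all breakpoints at most $\xi_t$ from the windows with target $t$. A HIGH answer makes $b_s\le F_{st}^i(\xi_t)$ for every $s$, so it removes all breakpoints at least $\xi_t$.

Whichever answer is given, at least $\min(r,N+1-r)$ of these pairs go from $k\ge 1$ breakpoints to at most $\lfloor k/2\rfloor$. Each of them loses at least one unit of weight. The expected loss is at least $N/4$, out of a total weight of at most $NB$.

Summing over targets, one iteration multiplies the expected total weight by at most $1-1/(4B)$. The total is a nonnegative integer, initially at most $n^2B$. The expected number of iterations is therefore $O(B\log(n^2B))=O(\log^2m)$. ∎

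### 4.4 Proof of Proposition 7

**Time and space.** Given the hubs and the history, an iteration takes expected time $O(|S_i|2^im\log n+mn\log m)$. Steps 1 and 3 fit within the same bound. We have $\mathbb E[|S_i|2^i]\le4\Lambda^2n$, and there are $O(\log n)$ levels. With Lemma 12, the total expected time is $O(mn\log^6m)$.

Between subroutine calls we store only the graph and a constant number of vectors indexed by $V$.

**Soundness.** Suppose (1) is feasible. By Proposition 5 and (F1), every $a_v$ is always low, and every finite $b_v$ is always high. By (F2), some feasible $x$ has $a_s\le x_s<b_s$.

The line $D$ comes from a closed walk at $s$, so $x_s\le D(x_s)$. Thus step 3 never reports infeasibility. All values assigned to $u$ are upper bounds, so the output is valid. For infeasible systems there is nothing to prove.

**Success probability.** Fix the cycle of one optimal lasso for each $v$ with $U_v<\infty$. Also fix one contradictory cycle, if there is any. With probability at least $7/8$, the conclusion of Lemma 8 holds for all these at most $n+1$ cycles. Assume that it does, and that infeasibility is not reported.

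Let $C$ be one of the fixed cycles, with $C_s\in\mathcal W_i(s,s)$. Consider step 3 at level $i$. Since $F_{ss}^i(z)\le z$, we have $(a_s,b_s)\subseteq J_{ss}$. This window has no breakpoint, so
$$D(z)=F_{ss}^i(z)\le\min\big(z,f_{C_s}(z)\big)\qquad\text{for all real }z\in[a_s,b_s).$$
The test supplies a point $z_0$ of this interval with $z_0\le D(z_0)$. Hence
$$D(z_0)=z_0\le f_{C_s}(z_0).$$
So $C$ is not contradictory, and therefore no contradictory cycle exists.

Thus $C$ has gain less than 1, and $z_0\le\phi(C_s)$. We claim that $u_s\le\phi(C_s)$. This is immediate if $b_s\le\phi(C_s)$. Otherwise, take $z\in(\phi(C_s),b_s)$. Then $z>z_0$ and $D(z)\le f_{C_s}(z)<z$. So $D$ has slope less than 1 and fixed point $z_0$, which proves the claim.

Finally, let $(P,C)$ be the fixed lasso at $v$, with $P$ ending at $w$. Let $Q$ be the path along $C$ from $w$ to $s$. Since $f_{C_w}\circ f_Q=f_Q\circ f_{C_s}$, we have $f_Q(\phi(C_s))=\phi(C_w)$. Therefore $(\Psi^{2n}u)_v\le f_{PQ}(u_s)\le U_v$. ∎

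### 4.5 Proof of Theorem 1

Run Proposition 7 on the system and on its mirror. Report infeasibility if either run does so, or if the returned vectors satisfy $-u'_v>u_v$ for some $v$. Otherwise apply Lemma 4. If the test rejects, repeat with fresh randomness.

Every output is correct. By Shostak's theorem and Lemma 4, each attempt produces an output with probability at least $3/4$, whether or not the system is feasible. This gives the time and space bounds.

It remains to bound bit lengths for rational input. Every line is a composition of $O(n)$ input maps, or the inverse of such a composition. Every query is the intersection of two such lines. Labels and bounds are obtained from queries or fixed points by applying $O(n\log n)$ input maps or their inverses. The accumulators of Lemma 10 are sums of $O(n)$ slopes. Lemma 4 adds only a further propagation and a one-variable problem. Thus all numbers have polynomial bit length, and the algorithm is strongly polynomial. ∎

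## 5. A deterministic algorithm

We use the standard greedy hitting-set bound. Given at most $n^2$ subsets of $V$, each of size at least $k$, the greedy algorithm finds a set of $O((n/k)\log n)$ vertices meeting all of them. Its time is $O(n^2)$ plus linear in the total size of the subsets. Applying this to paths in shortest-path trees follows King [Ki99].

**Lemma 13.** The task of Proposition 5 can be performed deterministically in $mn\cdot2^{O(\sqrt{\log n\log\log n})}$ time and polynomial space.

*Proof.* Fix a parameter $r\ge1$. Given $q\le n$ queries, put $k=\lceil rn/q\rceil$. If $2k\ge n$, probe every query with floor $-\infty$. This takes $O(qkm)=O(rmn)$ time.

Otherwise, run each trace for $2k$ rounds, again in $O(rmn)$ total time. Answer HIGH whenever $H_{2k}$ has a cycle of gain less than 1.

For each remaining query $(v,\xi)$ in which $v$ has no parent, consider the tree of descendants of $v$ in $H_{2k}$. Collect the root paths of the vertices at depth $k$ that have a descendant at depth $2k$. These vertices have disjoint subtrees of size greater than $k$. So each query contributes at most $n/k$ paths, of total size $O(n)$. Find a set $X$ of size $O(q\log n/r)$ that hits all collected paths.

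In a feasible system, a remaining query is high if and only if one of its labels on $X$ is high. One direction is Lemma 6(a). For the other, Lemma 6(c,d) gives a root path with at least $2k$ edges and only high labels. Its first $k$ edges form a collected path.

For each $w\in X$, sort the finite labels that the remaining queries give to $w$. Classify them by binary search, simultaneously for all $w$. This takes $O(\log n)$ recursive calls, each with at most $|X|$ queries.

Take $r=c\log n\cdot2^{\sqrt{\log n\log\log n}}$ for a large constant $c$. The recursion has depth $O(\sqrt{\log n/\log\log n})$ and branching $O(\log n)$. Each call does $O(rmn+n^2\log n)$ work of its own. This gives the bound. ∎

### Proof of Theorem 2

It suffices to give a procedure that always returns a valid vector within the time bound, and returns $x^*$ when (1) is feasible. We run it on the system and its mirror, and apply Lemma 4. Rejection then proves infeasibility.

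**Selection.** For a vertex $t$ with $x_t^*$ finite, order lines first by their value at $x_t^*$ and then by slope. Call the least line of a set *$t$-best*. Composing on the left with an increasing line preserves this order.

Suppose we are given sets of lines of total size $N$, each set attached to a vertex $t$. Compute their lower envelopes and merge the breakpoints attached to each $t$. Classify all breakpoints by simultaneous binary search. In each envelope, take the piece following the last low breakpoint, or the first piece if there is none.

This selects the $t$-best lines in $O(N\log N)$ time plus $O(\log N)$ calls to Lemma 13. If $x_t^*=\infty$ or the system is infeasible, it still selects some line of each set, which is all we need.

**Procedure.** Fix an integer $h\in[1,n]$.

1. Start with the empty walks. For $j=1,\dots,3h$ and all $s,t$, select $P_{st}^j$ from the walks $eP_{wt}^{j-1}$ with $e=(s,w)$, together with the empty walk if $s=t$. Store the walks by pointers. By induction, $P_{st}^j$ is $t$-best among walks from $s$ to $t$ with at most $j$ edges.
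2. Find a set $X$ of size $O((n/h)\log n)$ that hits every $P_{st}^h$ that is a simple path with exactly $h$ edges.
3. For $s,t\in X$, let $M_{st}^0$ be the line of $P_{st}^{3h}$. For $i=1,\dots,K=\lceil\log_2n\rceil$, select $M_{st}^i$ from $\{M_{sw}^{i-1}\circ M_{wt}^{i-1}:w\in X\}$.
4. For each $s$, consider the line of $P_{ss}^h$ and, if $s\in X$, the line $M_{ss}^K$. Let $u_s$ be the least fixed point among those with slope less than 1, or $\infty$ if there is none. Return $\Psi^nu$.

All lines come from walks of polynomial length, so the output is valid and all numbers have polynomial bit length. The time is $(mnh+(n/h)^3)\,n^{o(1)}\log m$. Taking $h=\lceil n^{1/2}/m^{1/4}\rceil$ gives the claimed bound.

**Correctness for feasible systems.** Call a walk $P$ from $s$ to $t$ *tight* if $x_s^*=f_P(x_t^*)<\infty$. Subwalks and concatenations of tight walks are tight. If a set of walks from $s$ to $t$ contains a tight walk $P$, then its $t$-best member is tight and has gain at most that of $P$.

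Induction on $i$ now gives the following.

> (∗) Suppose a tight walk from $s$ to $t$ is a concatenation of $2^i$ possibly empty walks, each with ends in $X$ and at most $3h$ edges. Then $M_{st}^i$ is the line of a tight walk of no greater gain.

Let $x_v^*<\infty$. The path and the cycle of an optimal lasso at $v$ are both tight. Among tight closed walks of gain less than 1 that are reachable from $v$ by tight edges, choose $C$ with the fewest edges. Every such minimizer is a simple cycle. Otherwise it would split into two shorter closed walks, one of gain less than 1.

If $|C|\le h$, then for any $s\in C$ the walk $P_{ss}^h$ is tight and has gain less than 1. So $u_s=x_s^*$.

If $|C|>h$, cut $C$ into segments of exactly $h$ edges and a remainder of fewer than $h$ edges. Replace each full segment, from $s$ to $t$ say, by $P_{st}^h$. The resulting closed walk $C'$ is tight, has gain less than 1, is reachable from $v$ by tight edges, and is no longer than $C$.

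So $C'$ is also a minimizer. It is therefore simple, and every replacement has exactly $h$ edges. Hence $X$ hits every replacement, and consecutive vertices of $X$ on $C'$ are at most $3h$ edges apart. By (∗), $u_s=x_s^*$ for any $s\in X\cap C'$.

In both cases, a tight simple path leads from $v$ to a vertex $s$ with $u_s=x_s^*$. Hence $(\Psi^nu)_v=x_v^*$. Coordinates with $x_v^*=\infty$ are correct by validity. ∎

## 6. Discounted all-pairs shortest paths

We reduce the problem to one DMDP and $n$ runs of Dijkstra's algorithm. This adapts Johnson's reweighting [J77] and uses Dijkstra's algorithm in the generalized form of Knuth [Kn77].

### Proof of Theorem 3

Keep only the edges inside strongly connected components, and drop the vertices left without edges. Let $\pi$ be the optimal cost vector of the resulting DMDP. It can be computed in $O(mn)$ deterministic time for a common discount factor [MTZ10], and by Theorem 1 in general.

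Every kept edge $e=(v,w)$ has reduced cost $\hat c_e=f_e(\pi_w)-\pi_v\ge0$. Every kept vertex has an outgoing kept edge of reduced cost 0.

Fix a target $t$, and write $\delta_v=\delta(v,t)=\inf_Pf_P(0)$, where $P$ ranges over walks from $v$ to $t$. This is finite whenever $v$ can reach $t$, since all $\gamma_e<1$. Also, $\delta_v\le f_e(\delta_w)$ for every edge $e=(v,w)$.

Process the components $K$ that can reach $t$ in reverse topological order. For $v\in K$, let $g_v$ be the minimum of $f_e(\delta_w)$ over edges $e=(v,w)$ leaving $K$. Include 0 in this minimum if $v=t$. If $K$ contains no edge, it is a single vertex $v$ and $\delta_v=g_v$.

Otherwise, the key observation is that $\delta\le\pi$ on $K$. To see this, follow edges of reduced cost 0 from $v$ for $N$ steps. Let the resulting walk $P$ end at $w$ and have gain $\gamma(P)$. Then
$$\delta_v\le f_P(\delta_w)=\pi_v+\gamma(P)(\delta_w-\pi_w),$$
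and the last term tends to 0 as $N\to\infty$.

Initialize $z_v=\min(0,g_v-\pi_v)$ on $K$. Repeatedly extract an unprocessed vertex $w$ of least label, and relax each edge $e=(v,w)$ inside $K$ by
$$z_v\leftarrow\min(z_v,\ \hat c_e+\gamma_ez_w).$$
All labels are nonpositive, so $\hat c_e+\gamma_ez_w\ge z_w$. Hence vertices are extracted in nondecreasing order of label, and no extracted label changes later.

At the end, $y=\pi+z$ satisfies $y\le g$, and $y_v\le f_e(y_w)$ for all edges inside $K$. Any walk from $s\in K$ to $t$ follows a walk $Q$ inside $K$ to some vertex $v$, and then stops or leaves $K$. Its cost is at least $f_Q(g_v)\ge y_s$. So $y\le\delta$.

Conversely, $\pi+z\ge\delta$ holds initially, because $\delta\le\min(\pi,g)$. Every relaxation preserves this inequality. Thus $y=\delta$.

With Fibonacci heaps, each target takes $O(m+n\log n)$ time. The total time after computing $\pi$ is $O(mn+n^2\log n)$. ∎
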